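\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\real}{{\bf R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\rot}{\mathop{\rm rot}}
\newcommand{\dive}{\mathop{\rm div}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\mbox{}\hfill QED\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Backward orbits and the Bardos-Tartar conjecture for the
Navier-Stokes equation on $\real^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
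\maketitle

\begin{abstract}
We show that the semiflow of the Navier-Stokes equation on $\real^2$ has
dense range in the energy norm, and that the initial data whose solutions
exist for all positive and negative times are dense. This establishes the
Bardos-Tartar conjecture in the whole plane. The result holds for every steady
force in $L^2$, and for flows of infinite energy with any prescribed circulation.
\end{abstract}

\section{Introduction}\label{intro}

In 1973, Bardos and Tartar \cite{BT} conjectured that the states of a
two-dimensional viscous fluid which can be continued backward in time are dense
in the energy space. The corresponding statement for the heat equation is
elementary, but a nonlinearity can easily destroy it. For the viscous Burgers
equation, for instance, it is ruled out by Oleinik's inequality $u_x\le 1/t$.
(See \cite{GT} for the backward behavior of several other dissipative equations.)
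For periodic flows, Constantin, Foias, Kukavica and Majda \cite{CFKM}
constructed invariant sets of solutions which grow at most exponentially as
$t\to-\infty$, and proved that their union is dense in the norm of $H^{-1}$.
Vukadinovic \cite{Vu} obtained density in the energy norm for a class of
filtered equations. Very recently, Barnes, Liew and Titi \cite{BLT} showed that
the union of the sets of \cite{CFKM} is dense in the energy norm, which settles
the conjecture on the torus.

These invariant sets are attached to the gaps between consecutive eigenvalues of
the Stokes operator. In the whole plane the spectrum is the half-line
$[0,\infty)$, and to our knowledge the question has remained open there. Nor
does it reduce to the periodic case in any evident way. An approximation on a
large torus is typically enormous in the past and need not be localized, so that
it cannot be transplanted to $\real^2$ with a small error. The purpose of this
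paper is to prove the conjecture in the plane.

The equation we consider is
\begin{equation}\label{NS}
  \partial_t u+(u\cdot\nabla)u=\Delta u-\nabla\pi+f\ ,\qquad \dive u=0\ ,
  \qquad x\in\real^2\ ,
\end{equation}
where the viscosity has been set equal to one. The force $f$ is an arbitrary
element of the space $H$ of square integrable, divergence free vector fields. A
planar flow with nonzero circulation has infinite energy, so the natural phase
spaces are the affine spaces $H_\alpha=\alpha u^G+H$, where $\alpha\in\real$ and
$u^G$ is the velocity field of the Oseen vortex. Let $S(t)$ be the semiflow
defined by \eqref{NS} on $H_\alpha$, and call a solution {\em eternal} if it is
defined for all $t\in\real$. We prove in Theorem~\ref{main} that, {\em for all
$\alpha$ and $f$, the range of $S(t)$ is dense in $H_\alpha$ for every $t>0$,
and so is the set of initial values of eternal solutions}. The result appears
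to be new already when $\alpha=0$ and $f=0$.

Our approach rests on two ideas. The first has a parallel in the work of Gallay
and Wayne \cite{GW} on long-time asymptotics in $\real^2$. They rescale the
equation, work in weighted spaces to circumvent the continuous spectrum, and
obtain manifolds of negative semi-orbits which are tangent to a slow spectral
subspace, together with rapidly contracting fibers \cite[Theorem~3.5]{GW}. If
such a manifold is nearly flat, and if the slow subspace is large, then a given
state $v$ lies close to a backward orbit. We obtain a similar picture for large data by
placing the spectral cut at a high wave number $N$. In the variables $Nx$ and
$N^2t$ the state $v$ has amplitude $1/N$, which is the source of the flatness.
The self-similar variables of \cite{GW} are singular at a finite negative time;
we use an exponential rescaling of the amplitude. The large
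solutions which occur in the past are controlled by the quadratic form
``enstrophy minus $N^2$ times energy'', which is the form behind the Dirichlet
quotients of \cite{CFKM}.

The second idea compensates for the absence of a gap. The quadratic form
degenerates on the circle $|k|=N$ in Fourier space, and gives no control of the
waves concentrated near that circle. We therefore tilt the fast subspace: to
each mode just outside the circle we attach its mirror image just inside, with
nearly the opposite amplitude. The two waves almost cancel in the region where
$v$ lives, and the form then controls a {\em weighted} norm. Far away the waves
may still carry an exponentially large energy. They are removed by letting the
solution run forward for a time comparable to the length of its past, and we
show that this loss of time is harmless.

The paper is organized as follows. Section~\ref{cauchy} recalls the Cauchy
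theory in $H_\alpha$. In Section~\ref{rescaled} we introduce the rescaled
variables and the tilted subspace, and we construct backward orbits by solving a
boundary value problem in time. Section~\ref{flat} contains the main estimate,
which says that these orbits end close to $v$ in a weighted norm. The density
results are deduced in Section~\ref{density}. Two appendices contain the
estimates near the circle $|k|=N$ and the bounds on the nonlinearity. No result
of \cite{CFKM} or \cite{BLT} is used in the proofs.

\medskip\noindent{\bf Notation:} We write $|a|_p$ for the norm in
$L^p(\real^2)$ and $(\cdot,\cdot)$ for the scalar product in $L^2$. The Fourier
transform $\hat a(k)$ is normalized to be unitary, and the support of $\hat a$
is called the spectrum of $a$. We set $\jx=(1+|x|^2)^{1/2}$,
$a^\perp=(-a_2,a_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$,
$a\times c=a_1c_2-a_2c_1$, and $\rot a=\partial_1a_2-\partial_2a_1$. A prime
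denotes a time derivative. The letter $C$ stands for positive constants whose
value may change from line to line.

\section{The Cauchy problem in the energy spaces}\label{cauchy}

The material in this section is standard. Let $\PP$ be the orthogonal
projection of $L^2(\real^2)^2$ onto $H$, and set $V=H\cap H^1$, $A=-\Delta$,
$D(A)=H\cap H^2$, and $B(a,c)=\PP(a\cdot\nabla)c$. The Oseen velocity is
$$
  u^G(x)=\frac{x^\perp}{2\pi|x|^2}\bigl(1-\e^{-|x|^2/4}\bigr)\ ,
$$
and $H_\alpha=\alpha u^G+H$ is a complete metric space for the distance
$|u-\tilde u|_2$. It contains every velocity field obtained by the Biot-Savart
law from a vorticity $\omega$ with $\int\omega\dd x=\alpha$ and
$\jx^m\omega\in L^2$ for some $m>1$, see \cite[Appendix~B]{GW}.

It is convenient to use vortices with compact spectrum. Fix a radial Schwartz
function $G_0$ of integral one, whose Fourier transform is supported in the unit
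disk and is constant near the origin. Let
$\Theta(x)=(2\pi|x|^2)^{-1}x^\perp\int_{|y|\le|x|}G_0\dd y$ be its velocity
field, and let $\Theta_\delta(x)=\delta\,\Theta(\delta x)$ for $0<\delta\le1$.
Then $\Theta-u^G\in H$, and
\begin{equation}\label{Theta}
  |\nabla^j\Theta_\delta(x)|\le C_j\,\delta^{1+j}\langle\delta x\rangle^{-1-j}\ ,
  \qquad |\Theta_\delta-\Theta|_2^2\le C\bigl(1+|\log\delta|\bigr)\ .
\end{equation}
The second bound holds because the Fourier transform of $\Theta_\delta-\Theta$
is bounded by $C/|k|$ and supported in an annulus $c\delta\le|k|\le1$. The
affine space
$$
  \cD_\alpha=\bigl\{\alpha\Theta+a\,\big|\,a\in H\ ,\
  \hat a\in C_c^\infty(\real^2\setminus\{0\})\bigr\}
$$
is dense in $H_\alpha$ and contains all the fields $\alpha\Theta_\delta$. Each
$b\in\cD_\alpha$ satisfies $|\nabla^jb|\le C\jx^{-1-j}$, with a constant
depending on $b$ and $j$. If $u=b+r$ with $b\in\cD_\alpha$, equation \eqref{NS}
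becomes
\begin{equation}\label{req}
  r'+Ar+L_br+B(r,r)=h_b\ ,
\end{equation}
where $L_br=\PP\dive(b\otimes r+r\otimes b)$ and $h_b=f+\Delta b-B(b,b)\in H$.

\begin{theorem}\label{wellposed}
For every $u_0\in H_\alpha$, equation \eqref{NS} has a unique solution
$u(t)=S(t)u_0$ such that $u(0)=u_0$ and
$u-b\in C^0([0,\infty),H)\cap L^2_{\rm loc}([0,\infty),V)$. The maps $S(t)$ are
continuous on $H_\alpha$. If $u_0$ stays in a bounded subset of $H_\alpha$, then
$|\nabla S(1)u_0|_2$ stays bounded.
\end{theorem}

This is the classical two-dimensional theory \cite[Chapter~III]{Te} applied to
\eqref{req}, in which the extra linear term has bounded coefficients; see also
\cite[Chapter~3]{MB}. The a priori bounds are
$$
  \frac{\rm d}{{\rm d}t}|r|_2^2+2|\nabla r|_2^2\le(1+2|\nabla b|_\infty)|r|_2^2+|h_b|_2^2\ ,
  \qquad \frac{\rm d}{{\rm d}t}|\nabla u|_2^2\le|f|_2^2\ .
$$
An eternal solution is a map $u:\real\to H_\alpha$ such that $u(t)=S(t-s)u(s)$
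whenever $s\le t$.

The conservation of energy and enstrophy by the nonlinear term will be used in
the following form.

\begin{lemma}\label{ident}
Let $\Lambda\in\real$ and $M=-\Delta-\Lambda$. For $a\in D(A)$ and
$b\in\cD_\alpha$ we have $(B(a,a),Ma)=0$, and
\begin{equation}\label{Phi}
  (L_ba,Ma)=\Phi_b(a):=\int_{\real^2}\sum_{i,j}a_ia_j\,\partial_i(Mb)_j\dd x\ .
\end{equation}
\end{lemma}

\proof By density we may take $a$ smooth with compact support. Let
$\omega=\rot a$ and $\omega_b=\rot b$. We have $(B(a,a),a)=0$ and
$(B(a,a),Aa)=\int\omega\,a\cdot\nabla\omega=0$. Next,
$(L_ba,a)=\int\sum a_ia_j\partial_ib_j$ and
$$
  (L_ba,Aa)=\int(b\cdot\nabla\omega+a\cdot\nabla\omega_b)\,\omega
  =-\int\omega_b\,a\cdot\nabla\omega=\int(a\cdot\nabla)a\cdot\nabla^\perp\omega_b\ .
$$
Since $\nabla^\perp\omega_b=\Delta b$, one more integration by parts gives
\eqref{Phi}. \QED

\section{Rescaled variables and backward orbits}\label{rescaled}

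Until the end of Subsection~\ref{fibers}, we fix $\alpha\in\real$, $f\in H$, a
target $v\in\cD_\alpha$, and a time $T>0$. The constants $C$ may depend on these
data, but not on the parameter $N$, which is always assumed to be sufficiently
large. We set
$$
  \Lambda=N^2\ ,\qquad \kappa=N^{-3}\ ,\qquad \delta=\e^{-4\Lambda T}\ ,\qquad
  \rho(x)=\langle\kappa x\rangle^{-1}\ .
$$
The operator $M=A-\Lambda$ has the symbol $\mu=|k|^2-\Lambda$, and its
quadratic form on $V$ is
$$
  Q(a)=\int_{\real^2}\mu\,|\hat a(k)|^2\dd k=|\nabla a|_2^2-\Lambda|a|_2^2\ .
$$
Let $P_\pm$ be the orthogonal projections onto the spectral subspaces
$E_\pm\subset H$ corresponding to $\pm\mu>0$. Besides $v$, we use the two
reference fields $b_0=\alpha\Theta_\delta$ and $b_1=\alpha\Theta_\kappa$. By
\eqref{Theta},
\begin{equation}\label{bdiff}
  |v-b_1|_2\le C(\log N)^{1/2}\ ,\qquad |b_1-b_0|_2+|v-b_0|_2\le CN\ .
\end{equation}
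These differences have their spectrum in a fixed disk, on which
$-\Lambda\le\mu\le-\Lambda/2$. Moreover, $|h_b|_2\le C$ for every convex
combination $b$ of $b_0$, $b_1$ and $v$.

Let $b(t)$ be such a convex combination, depending smoothly on $t$. Then $u$
solves \eqref{NS} if and only if the rescaled perturbation
$W=\e^{\Lambda t}(u-b(t))$ satisfies
\begin{equation}\label{Weq}
  W'+MW+L_bW+\e^{-\Lambda t}B(W,W)=\e^{\Lambda t}(h_b-b')\ .
\end{equation}
We study this equation for $-T\le t\le0$, in the Hilbert space
$$
  \cX=H^1((-T,0),H)\cap L^2((-T,0),D(A))\hookrightarrow C^0([-T,0],V)\ .
$$
We write $\|\cdot\|$ for the norm of $L^2((-T,0),H)$. If $W\in\cX$, then
$\frac{\rm d}{{\rm d}t}Q(W)=2(W',MW)$. Thus, by Lemma~\ref{ident}, any solution
of \eqref{Weq} in $\cX$ with $W(-T)\in E_-$ satisfies
\begin{equation}\label{energy}
  Q(W(0))+\|MW\|^2\le\|\e^{\Lambda t}(h_b-b')\|^2+2\int_{-T}^0|\Phi_b(W)|\dd t\ .
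\end{equation}
The nonlinear term, with its large coefficient $\e^{-\Lambda t}$, has
disappeared from this inequality.

We next define the tilted fast subspace. We use $(\mu,\theta)$ as coordinates
in Fourier space, where $\theta$ is the polar angle, so that
${\rm d}k=\frac12\,{\rm d}\mu\,{\rm d}\theta$. The reflection $k\mapsto k^*$
given by $(\mu,\theta)\mapsto(-\mu,\theta)$ preserves Lebesgue measure on the
annulus $|\mu|<\kappa$. Define $\cR$ by $\widehat{\cR a}(k)=\hat a(k^*)$ on that
annulus and $\widehat{\cR a}(k)=0$ elsewhere. Since $k^*$ is parallel to $k$
and $(-k)^*=-k^*$, the operator $\cR$ maps $H$ into itself. It has norm one and
maps $E_+$ into $E_-$. We set
\begin{equation}\label{Zdef}
  \cZ=\bigl\{y-(1-N^{-1})\cR y\,\big|\,y\in E_+\bigr\}\ .
\end{equation}
This is a closed subspace of $H$, whose elements have their spectrum in
$\{\mu\ge-\kappa\}$. For fields with spectrum in $\{|\mu|\le\Lambda/2\}$, we
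also introduce the norm
$$
  \|a\|_*=\int\Bigl(\int_0^{2\pi}|\hat a(\mu,\theta)|^2\dd\theta\Bigr)^{1/2}{\rm d}\mu\ .
$$
As is shown in Appendix~\ref{circle}, for all $R>0$,
\begin{equation}\label{AH}
  |a|_\infty\le|\hat a|_1\le C\|a\|_*\ ,\qquad
  \int_{\real^2}\frac{|a(x)|^2}{R^2+|x|^2}\dd x\le\frac{C}{RN}\,\|a\|_*^2\ .
\end{equation}
The next lemma, which is also proved there, is our substitute for a spectral gap.

\begin{lemma}\label{gap}
The form $Q$ is nonnegative on $\cZ\cap V$. Assume that $q\in\cZ\cap V$ and
$\sigma\ge N^{-1}$ satisfy $Q(q)\le\sigma^2$ and $|q|_2\le2\e^{3\Lambda T}$, and
let $z$ be the spectral projection of $q$ onto $\{\mu\le N\}$. Then
\begin{align}
  |q-z|_2&\le N^{-1/2}\sigma\ , & |Mz|_2&\le CN^{1/2}\sigma\ , &
  \|z\|_*&\le CN^{3/2}\sigma\ ,\label{gap1}\\
  |\jx^{-1}z|_2&\le C\sigma\ , & |\rho z|_\infty&\le CN^{1/2}\sigma\ , &
  |\rho z|_2&\le CN^{5/2}\sigma\ .\label{gap2}
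\end{align}
\end{lemma}

\begin{remark}
With $E_+$ in place of $\cZ$, the first two bounds in \eqref{gap2} would lose a
factor $N^{1/2}$, and the argument of Section~\ref{flat} would not close.
\end{remark}

We need two ways of estimating the nonlinearity. Both express the fact that
$B(a,a)$ is small when $Ma$ is small, and both are proved in
Appendix~\ref{nonlinear}.

\begin{lemma}\label{skew}
There is a bounded linear map $J$ from $H$ to the skew-symmetric bounded
operators on $H$ such that, for $a,c\in H$ and $\zeta\in C_c^\infty(\real^2)$,
\begin{equation}\label{Jloc}
  (J(a)c,\nabla^\perp\zeta)=\int_{\real^2}\zeta\;a\times c\dd x\ .
\end{equation}
If $a\in D(A)$, then $B(a,a)=J(a)Ma$ and
\begin{equation}\label{Jbound}
  \|J(a)\|_{H\to H}\le C\bigl(|Ma|_2+|\hat a|_1\bigr)\ ,\qquad
  |\hat a|_1\le C|a|_2^{1/2}|Ma|_2^{1/2}\ .
\end{equation}
\end{lemma}

Fix $\varphi\in C_c^\infty((-\frac12,\frac12))$ with $0\le\varphi\le1$ and
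$\varphi=1$ on $[-\frac14,\frac14]$, and let $\Pi=\varphi(M/\Lambda)$. Note
that $|(1-\Pi)a|_2\le4\Lambda^{-1}|Ma|_2$.

\begin{lemma}\label{weighted}
For $a\in D(A)$ and $N\kappa\le\beta\le\Lambda/2$,
\begin{align}
  |\rho\,\Pi B(a,a)|_2&\le CN^{-1}|\rho a|_\infty|Ma|_2\ ,\label{w1}\\
  |\rho\,\Pi L_va|_2&\le CN|\jx^{-1}a|_2\ ,\label{w2}\\
  |\rho a|_\infty&\le C\bigl(\beta^{1/2}|\rho\,\Pi a|_2+\beta^{-1/2}|Ma|_2\bigr)\ .\label{w3}
\end{align}
\end{lemma}

We can now construct the backward orbits. As in the Lyapunov-Perron method, the
fast component is prescribed in the past and the slow component at the present
time. Geometrically, the following result says that the set $S(T)(b_0+E_-)$
meets the fiber $v+\cZ$.

\begin{proposition}\label{exist}
There is a solution $u$ of \eqref{NS} on $[-T,0]$ such that
$U=\e^{\Lambda t}(u-b_0)$ belongs to $\cX$ and
$$
  U(-T)\in E_-\ ,\qquad u(0)-v\in\cZ\ ,\qquad
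  \sup_{-T\le t\le0}|U(t)|_2\le\e^{3\Lambda T}\ .
$$
\end{proposition}

\proof Let $p=v-b_0$. Given $\bar U\in\cX$, $g\in L^2((-T,0),H)$ and
$s\in[0,1]$, we first consider the linear problem
\begin{equation}\label{lin}
  U'+MU+s\,\e^{-\Lambda t}J(\bar U)MU=g\ ,\qquad P_+U(-T)=0\ ,\qquad U(0)-p\in\cZ\ .
\end{equation}
Let $U\in\cX$ be a solution. Since $p$ and $U(0)-p$ have disjoint spectra,
$Q(U(0))\ge Q(p)\ge-\Lambda|p|_2^2$. Also $Q(U(-T))\le0$. Taking the scalar
product of \eqref{lin} with $MU$, and using the skew-symmetry of $J(\bar U)$, we
obtain
\begin{equation}\label{lin1}
  \|MU\|^2\le\|g\|^2+\Lambda|p|_2^2\ .
\end{equation}
Let $I=\int_{-T}^0|U'|_2\dd t$. The field $y=P_+U(0)=P_+(U(0)-U(-T))$ has norm
at most $I$, and $U(0)=p+y-(1-N^{-1})\cR y$. Therefore
\begin{equation}\label{lin2}
  \sup_t|U|_2\le|p|_2+3I\ ,\qquad
  |U'|_2\le|g|_2+\bigl(1+\e^{\Lambda T}\|J(\bar U)\|_{H\to H}\bigr)|MU|_2\ .
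\end{equation}

The same estimates hold with $p$ replaced by zero. In that case, since
$\|J(\bar U)\|_{H\to H}\le C\sup_t|\bar U|_2$, they bound $\|U\|_\cX$ by a
multiple of $\|g\|$, uniformly in $s$. For $s=0$ and $p=0$, problem \eqref{lin}
is solved by $U=U_++U_-$, where
\begin{align*}
  U_+(t)&=\int_{-T}^t\e^{(\tau-t)M}P_+g(\tau)\dd\tau\ ,\\
  U_-(t)&=-(1-N^{-1})\,\e^{-tM}\cR U_+(0)-\int_t^0\e^{(\tau-t)M}P_-g(\tau)\dd\tau\ .
\end{align*}
Here $U_+\in\cX$ by maximal regularity, and $U_-\in\cX$ because $M$ is bounded
on $E_-$. By the method of continuity, the problem with $p=0$ is uniquely
solvable for $s=1$ as well. Subtracting the constant function $p$, we see that
the same is true of \eqref{lin}.

Now let $F(\bar U)$ be the solution of \eqref{lin} with $s=1$ and
$g=\e^{\Lambda t}h_{b_0}-L_{b_0}\bar U$. We claim that $F$ maps the set
$$
  \cK=\bigl\{U\in\cX\,\big|\,\|MU\|\le N^3\ ,\ \sup_t|U|_2\le\e^{3\Lambda T}\ ,\
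  \|U'\|\le\e^{5\Lambda T}\bigr\}
$$
into itself. Let $\bar U\in\cK$ and $U=F(\bar U)$. By \eqref{Theta},
$|L_{b_0}a|_2\le C\delta(N|a|_2+|Ma|_2)$, hence $\|g\|\le C$. Then
\eqref{bdiff} and \eqref{lin1} give $\|MU\|\le CN^2\le N^3$. Inserting
\eqref{Jbound} into \eqref{lin2} and applying H\"older's inequality in time, we
find
$$
  \sup_t|U|_2\le CN^3+C\e^{\Lambda T}\bigl(N^6+\e^{3\Lambda T/2}N^{9/2}\bigr)\le\e^{3\Lambda T}\ .
$$
Finally, $\|U'\|\le C\e^{4\Lambda T}N^3\le\e^{5\Lambda T}$ by \eqref{lin2}. This
proves the claim.

The set $\cK$ is nonempty, convex, closed and bounded in $\cX$. It is therefore
compact and metrizable in the weak topology. Suppose that
$\bar U_n\rightharpoonup\bar U$ in $\cK$ and that, along a subsequence,
$F(\bar U_n)\rightharpoonup U$. By the Aubin-Lions lemma, $\bar U_n\to\bar U$
strongly in $L^2((-T,0),L^2_{\rm loc})$. In view of \eqref{Jloc}, we can pass to
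the limit in \eqref{lin} after testing against $\nabla^\perp\zeta$ and a smooth
function of $t$. The boundary conditions are linear and pass to the limit too,
so $U=F(\bar U)$. Thus $F$ is weakly continuous, and it has a fixed point $U$ by
the Schauder-Tychonoff theorem. Since $J(U)MU=B(U,U)$, this fixed point solves
\eqref{Weq} with $b=b_0$, and $u(0)-v=U(0)-p\in\cZ$. \QED

\section{Flatness of the set of backward orbits}\label{flat}

Let $u$ be the solution given by Proposition~\ref{exist}. We set
$$
  w=\e^{\Lambda t}(u-v)\ ,\qquad q=w(0)\in\cZ\cap V\ ,\qquad m(t)=|Mw(t)|_2\ ,
$$
and we define $\sigma\ge N^{-1}$ by
\begin{equation}\label{sigma}
  \sigma^2=\Lambda^{-1}+Q(q)+\int_{-T}^0m^2\dd t\ .
\end{equation}
Since $|q|_2\le|U(0)|_2+|v-b_0|_2\le2\e^{3\Lambda T}$, Lemma~\ref{gap} applies,
and we denote by $z$ the field defined there. The aim of this section is the
following estimate.

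\begin{proposition}\label{flatness}
We have $\sigma\le C/N$.
\end{proposition}

To prove it, we apply \eqref{energy} with a reference field $b(t)$ which passes
from $b_0$ to $b_1$, and then from $b_1$ to $v$. A change of reference field
costs little if it is made early, when $\e^{\Lambda t}$ is small. On the other
hand, we can estimate $\Phi_b(W)$ only as long as $w$ remains close to $z$. The
two requirements are compatible if the changes are made when $\e^{\Lambda t}$
reaches the levels
$$
  \ell_2=N^{-17/8}\sigma\quad\hbox{and}\quad\ell_1=N^{-9/8}\sigma\ .
$$
Let $I_j=\{t\le0\,|\,\e^{\Lambda t}\ge\ell_j/2\}$ for $j=1,2$. Each $I_j$ is
either empty or an interval ending at $0$. Since $\sigma\ge N^{-1}$,
\begin{equation}\label{length}
  |I_j|\le C\Lambda^{-1}\log N\ ,\qquad I_1\subset I_2\subset(-T,0]\ .
\end{equation}

\begin{lemma}\label{slow}
The function $\eta(t)=|\rho(\Pi w(t)-z)|_2$ satisfies $\eta\le CN^{-3/8}\sigma$
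on $I_1$, and $\eta\le CN^{11/8}\sigma$ on $I_2$.
\end{lemma}

\proof Assume that $I_j$ is not empty, and let $\eta_j=\sup_{I_j}\eta<\infty$.
Since $\Pi z=z$, we have $\eta(0)\le N^{-1/2}\sigma$ by \eqref{gap1}. Equation
\eqref{Weq} with $b=v$ then gives
$$
  \eta_j\le N^{-1/2}\sigma+\int_{I_j}\Bigl(m+\e^{\Lambda t}|h_v|_2
  +|\rho\,\Pi L_vw|_2+\e^{-\Lambda t}|\rho\,\Pi B(w,w)|_2\Bigr){\rm d}t\ .
$$
The first two terms in the integral contribute at most
$|I_j|^{1/2}\sigma+C\Lambda^{-1}\le CN^{-1}\sigma\log N$. For the third, we note
that
\begin{equation}\label{wz}
  |\jx^{-1}(w-z)|_2\le|\rho(w-z)|_2\le\eta+4\Lambda^{-1}m\ .
\end{equation}
By \eqref{w2}, \eqref{gap2} and \eqref{length}, this term contributes at most
$CN^{-1}(\sigma+\eta_j)\log N$.

To bound the last term, we apply \eqref{w3} to $a=w-z$ and use Lemma~\ref{gap}:
$$
  |\rho w|_\infty\le C\bigl((1+\beta^{-1/2})N^{1/2}\sigma+\beta^{1/2}\eta_j+\beta^{-1/2}m\bigr)
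  \quad\hbox{on }I_j\ .
$$
Let $n_j=\sigma/\ell_j$. From the definition of $I_j$ and \eqref{sigma},
$$
  \int_{I_j}\e^{-\Lambda t}m\dd t\le\frac{2n_j}{N}\ ,\qquad
  \int_{I_j}\e^{-\Lambda t}m^2\dd t\le2n_j\sigma\ .
$$
Thus, by \eqref{w1}, the last term contributes at most
$$
  C\,\frac{n_j}{N^2}\Bigl((1+\beta^{-1/2})N^{1/2}\sigma+\beta^{1/2}\eta_j\Bigr)
  +C\,\frac{n_j}{N}\,\beta^{-1/2}\sigma\ .
$$
If $j=1$, then $n_1=N^{9/8}$, and the choice $\beta=N$ gives the bound
$CN^{-3/8}(\sigma+\eta_1)$. If $j=2$, then $n_2=N^{17/8}$, and the choice
$\beta=N^{-1/2}$ gives $CN^{11/8}\sigma+CN^{-1/8}\eta_2$. In both cases the terms
containing $\eta_j$ can be absorbed in the left-hand side. \QED

\noindent{\bf Proof of Proposition~\ref{flatness}.} Let $\chi$ be a smooth
nondecreasing function, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on
$[1,\infty)$. Let $\chi_j(t)=\chi(\e^{\Lambda t}/\ell_j)$. Then
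$\chi_1\le\chi_2$, and $\chi_j$ vanishes on $[-T,0]\setminus I_j$. We choose
$$
  b(t)=(1-\chi_2)b_0+(\chi_2-\chi_1)b_1+\chi_1v\ .
$$
The corresponding solution of \eqref{Weq} is $W=w+d$, where
$$
  d=\e^{\Lambda t}(v-b)=\e^{\Lambda t}\bigl((1-\chi_1)(v-b_1)+(1-\chi_2)(b_1-b_0)\bigr)\ .
$$
Both $1-\chi_j$ and $\chi_j'$ vanish unless $\e^{\Lambda t}\le\ell_j$, and
$|\chi_j'|\le C\Lambda$. By \eqref{bdiff},
$$
  \ell_1|v-b_1|_2+\ell_2|b_1-b_0|_2\le CN^{-17/16}\sigma\ .
$$
Since $|\mu|\le\Lambda$ on the spectrum of $d$, it follows that
\begin{equation}\label{dsmall}
  \Lambda\sup_t|d|_2^2+\|Md\|^2+\|\e^{\Lambda t}b'\|^2\le CN^{-1/8}\sigma^2\ .
\end{equation}
Now $W(-T)=U(-T)\in E_-$, so that \eqref{energy} holds. The fields $q$ and
$d(0)$ have disjoint spectra, hence $Q(W(0))\ge Q(q)-\Lambda|d(0)|_2^2$. Moreover
$\|MW\|^2\ge\frac12\|Mw\|^2-\|Md\|^2$ and
$\|\e^{\Lambda t}h_b\|^2\le C\Lambda^{-1}$. As $\Phi_b$ is linear in $b$, we
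arrive at
\begin{equation}\label{close}
  \sigma^2\le\frac{C}{\Lambda}+CN^{-1/8}\sigma^2+4\int_{-T}^0|\Phi_{b_0}(W)|\dd t
  +4\int_{I_2}|\Phi_{b_1}(W)|\dd t+4\int_{I_1}|\Phi_v(W)|\dd t\ .
\end{equation}

We estimate the three integrals in turn. First, \eqref{Theta} gives
$|\nabla Mb_0|\le C\Lambda\delta^2$, and $|W|_2\le2\e^{3\Lambda T}$ by
Proposition~\ref{exist} and \eqref{bdiff}. The first integral is thus bounded by
$C\Lambda\e^{-2\Lambda T}\le\Lambda^{-1}$.

Next, let $\gamma(t)=|\rho(W-z)|_2$. By \eqref{wz},
$\gamma\le\eta+4\Lambda^{-1}m+|d|_2$. Using Lemma~\ref{slow}, \eqref{length} and
\eqref{dsmall}, we obtain
\begin{equation}\label{gamma}
  \int_{I_1}\gamma^2\dd t\le C\,\frac{\log N}{\Lambda}\,N^{-3/4}\sigma^2\ ,\qquad
  \int_{I_2}\gamma^2\dd t\le C\,\frac{\log N}{\Lambda}\,N^{11/4}\sigma^2\ .
\end{equation}
Since $|\nabla Mb_1|\le C\Lambda\kappa^2\rho^2$, it follows from \eqref{gap2}
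that
$$
  \int_{I_2}|\Phi_{b_1}(W)|\dd t\le C\Lambda N^{-6}\int_{I_2}(N^5\sigma^2+\gamma^2)\dd t
  \le CN^{-1}\sigma^2\log N\ .
$$

Finally, $|\nabla Mv|\le C\Lambda\jx^{-2}$ and $|\jx^{-1}z|_2\le C\sigma$, so
that
$$
  |\Phi_v(W)-\Phi_v(z)|\le C\Lambda(\sigma\gamma+\gamma^2)\ .
$$
For $\Phi_v(z)$ itself we use the other side of identity \eqref{Phi}. As
$|k|\le2N$ on the spectrum of $z$, an integration by parts and Lemma~\ref{gap}
give
$$
  |\Phi_v(z)|=|(L_vz,Mz)|\le C|\jx^{-1}z|_2|\nabla Mz|_2\le CN^{3/2}\sigma^2\ .
$$
By \eqref{length} and \eqref{gamma}, the last integral in \eqref{close} is
therefore at most $CN^{-3/8}\sigma^2\log N$.

Altogether $\sigma^2\le C\Lambda^{-1}+CN^{-1/8}\sigma^2$, which proves the
proposition when $N$ is large. \QED

\section{The density of eternal solutions}\label{density}

By Proposition~\ref{flatness} and Lemma~\ref{gap}, the difference $u(0)-v$ is
small in a weighted norm. Its energy, however, may be as large as
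$\e^{6\Lambda T}$. We first show that this energy is dissipated without
affecting the evolution of $v$, and we then deduce the main theorem.

\subsection{Contraction along the fibers}\label{fibers}

\begin{proposition}\label{contract}
The solution $u$ of Proposition~\ref{exist} satisfies
$$
  |S(5T)u(-T)-S(4T)v|_2\le CN^{-1/2}\ .
$$
\end{proposition}

\proof For $0\le t\le4T$, let $u(t)=S(t)(v+q)$, $\bar u(t)=S(t)v$, and
$Z(t)=\e^{-tA}z$. By Theorem~\ref{wellposed}, $\sup_t|\bar u-v|_2$ and
$\int_0^{4T}|\nabla\bar u|_2^2\dd t$ are bounded by $C$. Since
$|k|^2\ge\Lambda-1$ on the spectrum of $z$, Proposition~\ref{flatness} and
\eqref{gap1} imply
$$
  \|Z(t)\|_*\le CN^{1/2}\e^{-(\Lambda-1)t}\ ,\qquad
  |MZ(t)|_2\le CN^{-1/2}\e^{-(\Lambda-1)t}\ .
$$
From \eqref{AH} and Lemma~\ref{skew}, we deduce that
\begin{gather*}
  |\bar u\otimes Z|_2\le C|\jx^{-1}Z|_2+|\bar u-v|_2|Z|_\infty\le C\|Z\|_*\ ,\\
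  |B(Z,Z)|_2\le C\bigl(|MZ|_2+\|Z\|_*\bigr)|MZ|_2\le C\e^{-(\Lambda-1)t}\ .
\end{gather*}
The remainder $r=u-\bar u-Z$ satisfies $r(0)=q-z$ and
$$
  r'+Ar+B(u,r)+B(r,\bar u+Z)+\PP\dive(\bar u\otimes Z+Z\otimes\bar u)+B(Z,Z)=0\ .
$$
We take the scalar product with $r$. We have $(B(u,r),r)=0$, and Ladyzhenskaya's
inequality $|r|_4^2\le C|r|_2|\nabla r|_2$ gives
$$
  |(B(r,\bar u+Z),r)|\le C(|\nabla\bar u|_2+|Z|_\infty)|r|_2|\nabla r|_2\ .
$$
Hence, by Young's inequality,
$$
  \frac{\rm d}{{\rm d}t}|r|_2^2\le C\bigl(1+|\nabla\bar u|_2^2+\|Z\|_*^2\bigr)|r|_2^2
  +C\|Z\|_*^2+|B(Z,Z)|_2^2\ .
$$
The time integral of the last two terms is at most $C/N$, and
$|r(0)|_2\le CN^{-3/2}$. Gronwall's lemma yields $|r(4T)|_2\le CN^{-1/2}$. On
the other hand,
$$
  |Z(4T)|_2\le\e^{-4(\Lambda-1)T}|q|_2\le C\e^{-\Lambda T}\ .
$$
Since $u(4T)=S(5T)u(-T)$ by uniqueness, the proof is complete. \QED

\subsection{The range of the semiflow}\label{range}

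\begin{theorem}\label{main}
Let $\alpha\in\real$ and $f\in H$.\\
{\bf (a)} For every $t>0$, the set $S(t)H_\alpha$ is dense in $H_\alpha$.\\
{\bf (b)} For every $u_*\in H_\alpha$ and every $\epsilon>0$, there is an eternal
solution $u$ of \eqref{NS} in $H_\alpha$ such that $|u(0)-u_*|_2\le\epsilon$.
Given any sequence $(c_n)$ of real numbers, one can require in addition that
$|u(-n)-\alpha u^G|_2\ge c_n$ for all $n\ge1$.
\end{theorem}

\proof Let $Y_t$ be the closure of $S(t)H_\alpha$. These sets decrease as $t$
increases. Letting $N\to\infty$ in Proposition~\ref{contract}, we see that
$S(4T)v\in Y_{5T}$ for all $v\in\cD_\alpha$ and all $T>0$. Since $\cD_\alpha$ is
dense and $S(4T)$ is continuous, it follows that $Y_{4T}=Y_{5T}$. As $T$ is
arbitrary, $Y_t$ is a closed set $Y$ independent of $t>0$. Every
$u_*\in H_\alpha$ is the limit of $S(t)u_*\in Y$ as $t\to0$. Thus $Y=H_\alpha$,
which proves {\bf (a)}.

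To prove {\bf (b)}, we first observe that the preimage under $S(1)$ of any
nonempty open set $O\subset H_\alpha$ is unbounded. Otherwise, by {\bf (a)} and
Theorem~\ref{wellposed}, the gradient would be bounded in $L^2$ on a dense
subset of $O$. By weak lower semicontinuity it would be bounded on all of $O$,
which is impossible.

We now use the classical Mittag-Leffler argument. Let $a_0=u_*$. Given $a_n$,
the set
$$
  O_n=\bigl\{a\in H_\alpha\,\big|\,|S(j)a-S(j)a_n|_2<2^{-n-1}\epsilon
  \ \hbox{ for }j=0,\dots,n\bigr\}
$$
is open and nonempty. We can therefore choose $a_{n+1}$ with
$S(1)a_{n+1}\in O_n$ and $|a_{n+1}-\alpha u^G|_2\ge c_{n+1}+\epsilon$. For each
integer $i\ge0$, the sequence $(S(n-i)a_n)_{n\ge i}$ is a Cauchy sequence. Its
limit, which we call $u(-i)$, satisfies $|u(-i)-a_i|_2\le2^{-i}\epsilon$. By
continuity, $S(1)u(-i-1)=u(-i)$. Setting $u(t)=S(t+i)u(-i)$ for $t\ge-i$, we
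obtain the desired eternal solution. \QED

In the absence of a force, the approximation holds in stronger norms as well.

\begin{corollary}\label{sobolev}
If $f=0$, the initial values of eternal solutions are dense in
$\alpha u^G+(H\cap H^s)$ for the distance of $H^s$, for every $s\ge0$.
\end{corollary}

\proof By parabolic smoothing, for $t>0$ the map $u_0\mapsto S(t)u_0-\alpha u^G$
sends bounded subsets of $H_\alpha$ to bounded subsets of $H^{s+1}$. By
interpolation, it is continuous from $H_\alpha$ to $H^s$. The set of initial
values of eternal solutions is invariant under $S(t)$ and dense in $H_\alpha$,
so its $H^s$ closure contains $S(t)v$ for every $v\in\cD_\alpha$. It remains to
note that $S(t)v\to v$ in $H^s$ as $t\to0$, and that $\cD_\alpha$ is dense for
this distance. \QED

\begin{remark}
When $f=0$, the field $\alpha u^G$ is the state at $t=0$ of the Oseen vortex,
which collapses to a point vortex as $t$ decreases to $-1$. By
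Corollary~\ref{sobolev}, it is nevertheless a limit, in every Sobolev norm, of
states with the same circulation and an infinite past.
\end{remark}

\begin{remark}
Velocity fields whose vorticity is smooth, compactly supported and of integral
$\alpha$ are dense in $H_\alpha$. By continuity, such initial data suffice in
Theorem~\ref{main}{\bf (a)}. We do not know whether density also holds for the
weighted vorticity norms of \cite{GW}. The proof relies on the conservation of
enstrophy, and does not apply to domains with no-slip boundary conditions.
\end{remark}

\appendix

\section{Estimates near the critical circle}\label{circle}

The second inequality in \eqref{AH} is a form of the trace estimate of Agmon and
H\"ormander \cite{AH}. We include a proof in order to display the dependence on
$N$.

\medskip\noindent{\bf Proof of \eqref{AH}.} The first inequality follows from
the Cauchy-Schwarz inequality in $\theta$. For the second, by Minkowski's
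inequality in $\mu$, it suffices to consider
$$
  E(x)=\int_0^{2\pi}g(\theta)\,\e^{{\rm i}\lambda(x_1\cos\theta+x_2\sin\theta)}\dd\theta\ ,
  \qquad\lambda\ge N/2\ ,
$$
and to show that $\int(R^2+|x|^2)^{-1}|E|^2\dd x\le C(RN)^{-1}\int|g|^2\dd\theta$.
Splitting the circle into four arcs, we may assume that $g$ is supported in
$[\pi/4,3\pi/4]$. We take $k_1=\lambda\cos\theta$ as integration variable. For
each $x_2$, Plancherel's theorem gives
$$
  \int_\real|E(x)|^2\dd x_1=2\pi\int\frac{|g(\theta)|^2}{\lambda\sin\theta}\dd\theta
  \le\frac CN\int|g|^2\dd\theta\ .
$$
Multiplying by $(R^2+x_2^2)^{-1}$ and integrating in $x_2$, we obtain the
result. \QED

\noindent{\bf Proof of Lemma~\ref{gap}.} Write $q=y-(1-N^{-1})\cR y$ with
$y\in E_+\cap V$. Let $y_1,y_2,y_3$ be the spectral projections of $y$ onto
$\{0<\mu<\kappa\}$, $\{\kappa\le\mu\le N\}$, and $\{\mu>N\}$. We have
$\cR y=\cR y_1$ and $Q(\cR y_1)=-Q(y_1)$, hence
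\begin{equation}\label{Qlow}
  Q(q)=\bigl(1-(1-N^{-1})^2\bigr)Q(y_1)+Q(y_2)+Q(y_3)\ge N^{-1}Q(y_1)+Q(y_2)+Q(y_3)\ .
\end{equation}
In particular $Q(q)\ge0$. Since $q-z=y_3$, we find $|q-z|_2^2\le N^{-1}\sigma^2$.
Also
$$
  |Mz|_2^2\le2\kappa Q(y_1)+NQ(y_2)\le CN\sigma^2\ .
$$
Let $\mu_0=\e^{-8\Lambda T}$. Applying the Cauchy-Schwarz inequality in $\mu$ on
the intervals $(0,\mu_0)$, $(\mu_0,\kappa)$ and $(\kappa,N)$, we obtain
\begin{align*}
  \|y_1\|_*&\le C\mu_0^{1/2}|q|_2+C\bigl(\log(\kappa/\mu_0)\bigr)^{1/2}Q(y_1)^{1/2}
  \le C\e^{-\Lambda T}+CN^{3/2}\sigma\le CN^{3/2}\sigma\ ,\\
  \|y_2\|_*&\le C(\log N)^{1/2}\sigma\ .
\end{align*}
We now decompose
$$
  z=(1-N^{-1})z_1+z_2\ ,\qquad z_1=y_1-\cR y_1\ ,\qquad z_2=N^{-1}y_1+y_2\ .
$$
Then $\|z_1\|_*\le CN^{3/2}\sigma$ and $\|z_2\|_*\le CN^{1/2}\sigma$, which
completes the proof of \eqref{gap1}. The last bound in \eqref{gap2} follows from
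\eqref{AH} with $R=\kappa^{-1}$.

It remains to prove the first two bounds in \eqref{gap2}. For $z_2$ they follow
from \eqref{AH} with $R=1$. For $z_1$ we use the cancellation
$$
  z_1(x)=\frac1{2\pi}\int_{0<\mu<\kappa}\hat y(k)
  \bigl(\e^{{\rm i}k\cdot x}-\e^{{\rm i}k^*\cdot x}\bigr)\dd k\ .
$$
Since $|k-k^*|\le2\mu/N$, the Cauchy-Schwarz inequality and \eqref{Qlow} give
$$
  |z_1(x)|\le CN^{-1}|x|\,\kappa\,Q(y_1)^{1/2}\le C\kappa|x|\sigma\ .
$$
Thus $|\rho z_1|_\infty\le C\sigma$. Using this pointwise bound for
$|x|\le N^2$, and \eqref{AH} with $R=N^2$ for $|x|\ge N^2$, we conclude that
$$
  |\jx^{-1}z_1|_2^2\le C\kappa^2N^4\sigma^2+CN^{-3}\|z_1\|_*^2\le C\sigma^2\ .
$$
This proves Lemma~\ref{gap}. \QED

\section{Bounds on the nonlinear term}\label{nonlinear}

{\bf Proof of Lemma~\ref{skew}.} The fields $a_j=\nabla^\perp\psi_j$ with
$\psi_j\in C_c^\infty(\real^2)$ are dense in $H$. For such fields, define
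$$
  \cT(a_1,a_2,a_3)=\int_{\real^2}\psi_1\;a_2\times a_3\dd x
  =\int_{\real^2}\psi_1\;\nabla\psi_2\times\nabla\psi_3\dd x\ .
$$
Integration by parts shows that $\cT$ is totally antisymmetric. Wente's
inequality \cite{We,CLMS} states that
$|\cT(a_1,a_2,a_3)|\le C|a_1|_2|a_2|_2|a_3|_2$, with a universal constant. Hence
$\cT$ extends continuously to $H^3$, and we define $J$ by
$(J(a)c,\tilde c)=\cT(a,c,\tilde c)$. Then $J(a)$ is skew-symmetric,
$\|J(a)\|_{H\to H}\le C|a|_2$, and \eqref{Jloc} follows by a cyclic permutation
of the arguments.

If $a\in D(A)$ and $\omega=\rot a$, then $Aa=-\nabla^\perp\omega$, so that
$a\times Ma=a\times Aa=-a\cdot\nabla\omega$. Therefore
$$
  (B(a,a),\nabla^\perp\zeta)=-\int\zeta\,a\cdot\nabla\omega\dd x=(J(a)Ma,\nabla^\perp\zeta)\ ,
$$
which gives $B(a,a)=J(a)Ma$.

To prove \eqref{Jbound}, we split $a$ into its spectral projections onto
$\{|k|^2\le\Lambda/2\}$ and onto the complement. The first part has $L^2$ norm
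at most $2\Lambda^{-1}|Ma|_2$. The second is of the form $\nabla^\perp\psi$,
with $\psi\in H^1$ and $|\psi|_\infty\le C|\hat a|_1$, and the definition of
$\cT$ shows that $\|J(\nabla^\perp\psi)\|_{H\to H}\le|\psi|_\infty$. Finally,
for all $\beta>0$,
$$
  |\hat a|_1^2\le\bigl(\beta^2|a|_2^2+|Ma|_2^2\bigr)\int_{\real^2}\frac{{\rm d}k}{\beta^2+\mu^2}
  \le\pi^2\bigl(\beta|a|_2^2+\beta^{-1}|Ma|_2^2\bigr)\ ,
$$
and it remains to optimize in $\beta$. \QED

\noindent{\bf Proof of Lemma~\ref{weighted}.} Let $\omega=\rot a$ and
$\psi=\Delta^{-1}\Pi\omega$, so that $\Pi a=\nabla^\perp\psi$. The operators
$\Pi\PP$, $N^{-1}\Pi\PP\dive$ and $a\mapsto N\psi$ are convolutions with kernels
of the form $N^2K(Nx)$, where $K$ is a Schwartz function independent of $N$.
Since
\begin{equation}\label{peetre}
  \rho(x)\le(1+\kappa|x-y|)\,\rho(y)\ ,\qquad x,y\in\real^2\ ,
\end{equation}
they are bounded, uniformly in $N$, for the norms $|\rho\,\cdot|_2$ and
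$|\rho\,\cdot|_\infty$. As $|v|\le C\jx^{-1}$, this proves \eqref{w2}.

Next, $(a\cdot\nabla)a-\omega a^\perp=\frac12\nabla|a|^2$ and
$\psi(\Pi a)^\perp=-\frac12\nabla\psi^2$ are gradients. Hence
$$
  B(a,a)=\PP\Bigl((\omega+\Lambda\psi)\,a^\perp-\Lambda\psi\,\bigl((1-\Pi)a\bigr)^\perp\Bigr)\ .
$$
The Fourier transform of $\omega+\Lambda\psi$ has modulus
$|k|\,\bigl|1-\Lambda|k|^{-2}\varphi(\mu/\Lambda)\bigr|\,|\hat a|$. The factor in
front of $|\hat a|$ equals $|\mu|/|k|$ if $|\mu|\le\Lambda/4$, and is at most
$C|k|$ otherwise. In both cases it is bounded by $C|\mu|/N$. Thus
$$
  |\omega+\Lambda\psi|_2\le CN^{-1}|Ma|_2\ ,\qquad
  |\rho\psi|_\infty\le CN^{-1}|\rho a|_\infty\ ,\qquad
  \Lambda|(1-\Pi)a|_2\le4|Ma|_2\ ,
$$
and \eqref{w1} follows.

To prove \eqref{w3}, let $\Pi_\beta=\varphi(M/\beta)$. Since
$\beta\le\Lambda/2$, we have $\Pi_\beta=\Pi_\beta\Pi$. By Plancherel's theorem,
the kernel $K_\beta$ of $\Pi_\beta$ satisfies
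$$
  |(1+\kappa|x|)K_\beta|_2\le C\beta^{1/2}(1+\kappa N/\beta)\le C\beta^{1/2}\ .
$$
Together with \eqref{peetre}, this gives
$|\rho\,\Pi_\beta a|_\infty\le C\beta^{1/2}|\rho\,\Pi a|_2$. On the other hand,
$$
  |(1-\Pi_\beta)a|_\infty\le\Bigl(\int_{|\mu|\ge\beta/4}\frac{{\rm d}k}{\mu^2}\Bigr)^{1/2}|Ma|_2
  \le C\beta^{-1/2}|Ma|_2\ .
$$
Adding the last two bounds, we obtain \eqref{w3}. \QED

\end{document}
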